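\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\calclayout
\newtheorem{dummy}{anything}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{remark}[dummy]{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bF}{\mathbb F}
\newcommand{\bL}{\mathbb L}
\newcommand{\bS}{\mathbb S}
\newcommand{\bd}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ztwo}{\bZ_{(2)}}
\newcommand{\Zp}{\bZ_{(p)}}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Homology manifolds which admit no surgery problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 7$ we construct closed ANR homology manifolds which receive no map of degree one from a closed topological manifold. Their Spivak normal fibrations have no topological reduction. This shows that the reduction theorem of Ferry and Pedersen is false, and settles the question raised by the work of Hebestreit, Land, Weiss and Winges. The examples come from a general existence theorem: a Poincar\'e complex of dimension at least $6$, which is reducible over its middle skeleton, has the homotopy type of a homology manifold if its periodic total surgery obstruction vanishes.
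\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected, finite, oriented Poincar\'e complex of dimension $n$, with fundamental group $\pi$ and Spivak normal fibration $\nu_X$. A \emph{surgery problem} with target $X$ is a degree one normal map from a closed topological manifold to $X$. There is one if and only if $\nu_X$ has a $TOP$ reduction. When $X$ is itself a manifold, the surgery obstructions factor through the composite
$$H_n(X;\bL_\bullet)\xrightarrow{\ i_\bullet\ } H_n(X;\bL)\xrightarrow{\ A\ } L_n(\bZ\pi).$$
Here $\bL$ is the periodic quadratic $L$-spectrum of $\bZ$, $\bL_\bullet$ is its cover with zeroth space $G/TOP$, and $A$ is the assembly map. Hambleton \cite{ham} used this factorization to study the obstructions which occur on closed manifolds. He showed that, at odd primes, there are $\bL_\bullet$-homology classes which no closed manifold surgery problem represents.

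To account for the difference between $\bL_\bullet$ and $\bL$ one has to go beyond manifolds. A \emph{closed homology $n$-manifold} is a compact, finite-dimensional ANR $Z$ with
$$H_*(Z,Z\setminus\{z\};\bZ)\cong H_*(\bR^n,\bR^n\setminus\{0\};\bZ)\qquad\text{for all } z\in Z.$$
Quinn's resolution obstruction \cite{quinn-res} takes values in the cokernel of $i_\bullet$, and Bryant, Ferry, Mio and Weinberger \cite{bfmw} proved that it can be non-zero. The surgery theory of homology manifolds was then based on two statements.
\begin{enumerate}
\item[(a)] The Spivak fibration of a closed homology manifold has a $TOP$ reduction (Ferry--Pedersen \cite[Theorem~16.6]{fp}).
\item[(b)] For $n\geq 6$, the complex $X$ is homotopy equivalent to a closed homology manifold if and only if its periodic total surgery obstruction $s(X)$ vanishes \cite{bfmw}.
\end{enumerate}
Hebestreit, Land, Weiss and Winges \cite{hlww} discovered that these statements contradict each other. They found a Poincar\'e complex with $s(X)=0$ and no $TOP$ reduction. The erratum \cite{erratum} retains (b) under the extra hypothesis that $\nu_X$ is reducible. The homology manifolds obtained in this way all satisfy (a), so it remained to decide whether every homology manifold is the target of a surgery problem. We show that the answer is no, even if the bundle data are ignored.

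\begin{thma}
Let $p$ be an odd prime and $n\geq 2p+1$. There is a closed, oriented homology $n$-manifold $Z$ such that every map to $Z$ from a closed, oriented, topological $n$-manifold has degree divisible by $p$. In particular, $\nu_Z$ has no $TOP$ reduction. If $n\neq 2p+2$, then $Z$ can be chosen simply-connected.
\end{thma}

\begin{remark}
For $p=3$ we obtain examples in all dimensions $n\geq 7$. This range is sharp for the statement about degrees, since Thom \cite{thom} proved that integral homology classes of dimension at most $6$ are represented by manifolds. There is no such example at the prime $2$, because every integral class has an odd multiple which is represented by a manifold.
\end{remark}

The examples are obtained by proving (b) for a class of Poincar\'e complexes which need not be reducible.

\begin{thmb}
Let $X$ be a connected, finite, oriented Poincar\'e complex of dimension $n\geq 6$, and suppose that $\nu_X$ has a $TOP$ reduction over the $\lfloor n/2\rfloor$-skeleton. Assume that either
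\begin{enumerate}
\item[(i)] $s(X)=0$, or
\item[(ii)] $X$ is simply-connected and $H_*(X;\Ztwo)\cong H_*(S^n;\Ztwo)$.
\end{enumerate}
Then $X$ is homotopy equivalent to a closed homology $n$-manifold.
\end{thmb}

Condition (i) is also necessary \cite[\S 25]{ranicki}. Case (ii) is the one used for Theorem A, and its proof does not involve the total surgery obstruction.

\begin{remark}
The first two non-zero homotopy groups of $B(G/TOP)$ are $\bZ/2$ in degree $3$ and $\bZ$ in degree $5$. Hence the hypothesis on the skeleton is automatic when $n\leq 9$ and $H^3(X;\bZ/2)=0$. We do not prove (b) in general: our method does not remove the hypothesis on the skeleton.
\end{remark}

As in \cite{bfmw}, the homology manifold is a limit of Poincar\'e complexes, each made by gluing two manifolds along a homotopy equivalence, with finer and finer control. (The idea of presenting Poincar\'e complexes by such gluings goes back to Jones \cite{jones}.) Every stage of the construction in \cite{bfmw} uses a normal map to the whole complex. We remove instead a handlebody of less than half the dimension, and do surgery only on its complement, where the $\pi$--$\pi$ theorem applies. The failure of reducibility is carried by the gluing map. The obstruction to controlling this map lies in \emph{periodic} $L$-homology, and it can vanish there although the complex is not reducible. The observation that the periodic obstruction disappears at odd primes is due to \cite{hlww}.

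Throughout, manifolds are topological, compact and oriented, and the Wall groups are the groups $L^h_*$.

\section{The periodic assembly map}\label{sec:assembly}

A degree one normal map $f\colon N'\to N$ of closed $m$-manifolds has a normal invariant in $[N,G/TOP]\cong H_m(N;\bL_\bullet)$. We write $t(f)\in H_m(N;\bL)$ for its image. A homotopy equivalence is regarded as a normal map in the usual way.

\begin{lemma}\label{lem:odd}
Let $q\colon N\to Y$ be a map, and suppose that $(N,q)$ and $(N',qf)$ are both zero in the oriented topological bordism group of $Y$. Then $q_*t(f)\in H_m(Y;\bL)$ has $2$-power order.
\end{lemma}

\begin{proof}
The symmetrization map from quadratic to symmetric $L$-theory is an equivalence after inverting $2$. It sends $t(f)$ to the difference $f_*[N']_{\bL}-[N]_{\bL}$ of the symmetric fundamental classes \cite[\S\S 16, 18]{ranicki}. The images of these classes in the $L$-homology of $Y$ are bordism invariants, and so both are zero.
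\end{proof}

The rest of this section is needed only for case (i) of Theorem B. The periodic structure groups of a connected complex $Y$ fit into a natural exact sequence
$$H_n(Y;\bL)\xrightarrow{A}L_n(\bZ\pi_1Y)\xrightarrow{\bd}\bS_n(Y)\longrightarrow H_{n-1}(Y;\bL).$$
We write $s(X)\in\bS_n(X)$ for the image of Ranicki's total surgery obstruction. A homotopy equivalence $f\colon N'\to N$ of closed $(n-1)$-manifolds has a structure invariant $s(f)\in\bS_n(N)$, which is the total surgery obstruction of its mapping cylinder relative to the boundary. These invariants have the following properties \cite[\S\S 17, 18]{ranicki}.
\begin{enumerate}
\item[(S1)] The image of $s(f)$ in $H_{n-1}(N;\bL)$ is $t(f)$.
\item[(S2)] If $W$ is a normal bordism from $f$ to a homotopy equivalence $f_1$, with Wall obstruction $\sigma(W)$, then $s(f_1)-s(f)=\pm\bd\sigma(W)$.
\item[(S3)] If $X$ is the union of two $n$-manifolds, glued along their boundaries by $f$, then $s(X)$ is the image of $\pm s(f)$.
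\end{enumerate}

\section{The controlled surgery theorems}\label{sec:control}

Let $B$ be a compact metric space, and suppose that $Y$ is equipped with a control map $Y\to B$. A homotopy in $Y$ is a \emph{$\delta$-homotopy over $B$} if its tracks have images of diameter less than $\delta$. A map $f\colon Y'\to Y$ is a \emph{$\delta$-equivalence} if it has a homotopy inverse for which both homotopies are $\delta$-homotopies. Here $Y'$ is controlled by composing with $f$.

We call $f$ \emph{$(\delta,j)$-connected} if it has the following lifting property. Let $(K,K_0)$ be a finite CW pair of dimension at most $j$, with maps $a\colon K\to Y$ and $a_0\colon K_0\to Y'$ such that $fa_0=a|K_0$. Then $a_0$ has an extension $b\colon K\to Y'$ such that $fb$ is $\delta$-homotopic to $a$ rel $K_0$. If $Y=B$, the control map is the identity. (The $(\delta,2)$-connected maps are called $UV^1(\delta)$ in \cite{bfm} and $(\delta,1)$-connected in \cite{pqr}.)

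The letter $c$ will denote a constant, depending only on $n$ and on the control space, which may increase from one use to the next. The following facts will be used without comment. Controlled equivalences and controlled $j$-connected maps are preserved by composition and by controlled homotopy, with the error multiplied by $c$. A $\delta$-equivalence is $(c\delta,j)$-connected for every $j$. A map between two unions of compact ANRs, which is a $\delta$-equivalence on both pieces and on their intersection, is a $c\delta$-equivalence. The usual proofs apply, since each one concatenates a bounded number of the given homotopies.

A Poincar\'e complex or pair is \emph{$\delta$-Poincar\'e over $B$} if cap product with the fundamental class is a $\delta$-controlled chain equivalence, for a sufficiently fine cell structure \cite[\S 2]{bfmw}. For a compact finite-dimensional ANR one uses a finite complex which is equivalent to it with arbitrarily fine control. This property is preserved by controlled equivalences. If two manifolds are glued along boundary components by a $\delta$-equivalence, then the union is a $c\delta$-Poincar\'e complex or pair \cite[\S 4]{bfmw}.

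We need three theorems. The first is the controlled form of a theorem of Bestvina and Walsh.

\begin{theorem}[{\cite{bfm}; see also \cite[\S 4]{bfmw}}]\label{thm:bw}
Let $M$ be a connected manifold of dimension at least $5$, and let $B'$ be a connected finite polyhedron with a control map $B'\to B$. Suppose that $f\colon M\to B'$ is $(\delta,2)$-connected over $B$.
\begin{enumerate}
\item[(i)] The map $f$ is $c\delta$-homotopic over $B$ to a map which is $(\eta,2)$-connected over $B'$ for every $\eta>0$.
\item[(ii)] If $f|\bd M$ is $(\eta,2)$-connected over $B'$, then $f$ is $c\delta$-homotopic over $B$, rel $\bd M$, to a map which is $(c\eta,2)$-connected over $B'$.
\end{enumerate}
\end{theorem}

The second is the controlled $\pi$--$\pi$ theorem.

\begin{theorem}[\cite{ferry}]\label{thm:pipi}
Let $B$ be a connected finite polyhedron, $n\geq 6$ and $\epsilon>0$. There exists $\delta>0$ with the following property. Let $(E,N)$ be an $n$-dimensional $\delta$-Poincar\'e pair over $B$, such that $N\to B$ and $E\to B$ are $(\delta,2)$-connected. Then every degree one normal map from a manifold with boundary to $(E,N)$ is normally bordant to an $\epsilon$-equivalence of pairs.
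\end{theorem}

The third describes controlled surgery when the target is a manifold.

\begin{theorem}[{\cite{pqr,ferry}}]\label{thm:surgery}
Let $B$ be a connected finite polyhedron and $m\geq 5$. For every sufficiently small $\epsilon>0$ there exists $0<\delta<\epsilon$ such that the following hold, for every closed $m$-manifold $N$ and every $(\delta,2)$-connected map $q\colon N\to B$.
\begin{enumerate}
\item[(i)] A degree one normal map $f\colon N'\to N$ is normally bordant to an $\epsilon$-equivalence if and only if $q_*t(f)=0$ in $H_m(B;\bL)$.
\item[(ii)] A normal bordism $W\to N\times I$ between $\epsilon$-equivalences has an obstruction $\sigma_q(W)\in H_{m+1}(B;\bL)$. It is additive under unions of bordisms and natural in $B$, and it assembles to the Wall obstruction. If the ends are $\delta$-equivalences and $\sigma_q(W)=0$, then $W\to N\times I$ is normally bordant rel boundary to an $\epsilon$-equivalence.
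\item[(iii)] Given a $\delta$-equivalence $f\colon N'\to N$ and a class $\alpha\in H_{m+1}(B;\bL)$, there is a normal bordism from $f$ to an $\epsilon$-equivalence with obstruction $\alpha$.
\end{enumerate}
\end{theorem}

For case (i) of Theorem B we also use the comparison with the uncontrolled surgery sequence. In the setting of Theorem \ref{thm:surgery}, the structure invariants of the controlled equivalences come from $H_{m+1}(B,N;\bL)$ (see \cite[\S 2]{dfw}). Consequently:
\begin{enumerate}
\item[(S4)] If $f\colon N'\to N$ is a $\delta$-equivalence over $B$, then $q_*s(f)=0$ in $\bS_{m+1}(B)$.
\end{enumerate}

\section{The proof of Theorem B (improving the control)}\label{sec:step}

Fix $X$ as in Theorem B, and put
$$k=\lfloor (n-1)/2\rfloor,\qquad l=n-k-1=\lfloor n/2\rfloor .$$
Then $2\leq k\leq l$. The hypothesis on $\nu_X$ enters only through the next lemma.

\begin{lemma}\label{lem:reducible}
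Let $E\to X$ be a map from a complex with $H^j(E;\mathcal M)=0$ for all $j>l$ and all local coefficient systems $\mathcal M$. Then the pullback of $\nu_X$ to $E$ has a $TOP$ reduction.
\end{lemma}

\begin{proof}
The obstructions to deforming the map into $X^{(l)}$ lie in the groups $H^j(E;\pi_j(X,X^{(l)}))$ with $j>l$, and these vanish.
\end{proof}

Let $C$ and $D$ be connected $n$-manifolds, and let $h\colon\bd D\to\bd C$ be a homotopy equivalence compatible with the orientations. We write $C\cup_hD$ for the union of $C$, $D$ and the mapping cylinder of $h$. This is a compact, finite-dimensional ANR, and a Poincar\'e complex.

\begin{definition}\label{def:patch}
A \emph{$\delta$-patch space over $B$} is a space $P=C\cup_hD$ with a map $u\colon P\to B$, constant along the lines of the mapping cylinder, such that, over $B$,
\begin{enumerate}
\item[(P1)] $h$ is a $\delta$-equivalence;
\item[(P2)] $\bd C\to C$ is $(\delta,k)$-connected;
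\item[(P3)] $u|D\colon D\to B$ is $(\delta,2)$-connected.
\end{enumerate}
\end{definition}

Such a space is $c\delta$-Poincar\'e over $B$. By (P1) and (P2), the part of a $k$-complex in $P$ which lies outside $D$ can be pushed into $\bd D$ by a $c\delta$-homotopy. Thus $D\to P$ is $(c\delta,k)$-connected. It follows from (P3) that $u$ is $(c\delta,2)$-connected.

The next control space will be a polyhedral substitute for $P$. Embed $P$ in $\bR^{2n+1}\subset\bR^{2n+4}$. It has a mapping cylinder neighbourhood $B'$ \cite[\S 3]{quinn-ends}, which admits a PL structure by the product structure theorem \cite{ks}. We call $B'$ a \emph{thickening} of $P$. It comes with a retraction $\rho\colon B'\to P$, and with a deformation of $B'$ into $P$ which is stationary over $P$.

\begin{proposition}\label{prop:step}
Let $B$ be a finite polyhedron homotopy equivalent to $X$, and let $\epsilon>0$. There exists $\delta>0$ with the following property. Let $u\colon P\to B$ be a $\delta$-patch space such that $u$ is a homotopy equivalence. Let $B'$ be a thickening of $P$, controlled over $B$ by $r=u\rho$. Then for every $\eta>0$ there is an $\eta$-patch space $u'\colon P'\to B'$ over $B'$, such that $u'$ is an $\epsilon$-equivalence over $B$.
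\end{proposition}

\begin{proof}
We use two sequences of constants
$$\epsilon\gg\epsilon_2\gg\epsilon_1\gg\delta,\qquad\qquad \eta\gg\eta_2\gg\eta_1\gg\eta_0 .$$
They are chosen from left to right, each small enough for the applications of Theorems \ref{thm:pipi} and \ref{thm:surgery} below. The first sequence depends only on $B$, $n$ and $\epsilon$. The second is chosen after $B'$ and $r$ are given. We also require that $r$ take sets of diameter less than $\eta_2$ to sets of diameter less than $\delta$.

\medskip
\noindent\emph{Step 1: a new handlebody.}
Write $P=C\cup_hD$. The inclusion $D\to B'$ is $(c\delta,2)$-connected over $B$. By Theorem \ref{thm:bw}(i), it is $c\delta$-homotopic over $B$ to a map which is $2$-connected with arbitrarily fine control over $B'$. Extend the homotopy over $P$, using the mapping cylinder coordinate, and let
$$\phi\colon P\to B'$$
be the resulting map. It is a $c\delta$-equivalence over $B$. From now on, $P$ and its subspaces are controlled over $B'$ by $\phi$, and over $B$ by $r\phi$. Since $r\phi$ is $c\delta$-homotopic to $u$, all the previous estimates over $B$ remain valid with a larger $c$.

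Remove a thin collar from $D$. The remainder has a handle decomposition, in order of increasing index, whose handles have arbitrarily small diameter (see \cite[Essay III]{ks} and \cite[\S 6]{quinn-ends}). Let $C'\subset\Int D$ be the union of the handles of index at most $k$, and put
$$N=\bd C',\qquad E=P\setminus\Int C',\qquad q=\phi|N .$$
The manifold $D$ is obtained from $C'$ by adding small handles of index greater than $k$, and a thin collar. Dually, $C'$ is built on $N$ from small handles of index at least $n-k=l+1$. By general position, we can therefore arrange that, over $B'$,
\begin{enumerate}
\item[(a)] $C'\to D$ is $(\eta_0,k)$-connected;
\item[(b)] $N\to C'$ and $E\to P$ are $(\eta_0,l)$-connected.
\end{enumerate}
It follows that $q$ is $(c\eta_0,2)$-connected over $B'$. It also follows that $N\to B$ and $E\to B$ are $(c\delta,2)$-connected over $B$.

\medskip
\noindent\emph{Step 2: surgery on the complement.}
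The space $E$ is the union of the manifolds $C$ and $D\setminus\Int C'$ along $h$. Hence $(E,N)$ is a $c\delta$-Poincar\'e pair over $B$. The pair $(P,C')$ is $k$-connected, since both $C'\to D$ and $D\to P$ are $k$-connected. Moreover $\pi_1E\cong\pi_1P$ by (b). Thus
$$H^j(E;\mathcal M)\cong H_{n-j}(E,N;\mathcal M)\cong H_{n-j}(P,C';\mathcal M)=0\qquad\text{for } j>l.$$
The Spivak fibration of $(E,N)$ is the restriction of $\nu_P$, so it has a $TOP$ reduction by Lemma \ref{lem:reducible}. Transversality gives a degree one normal map to $(E,N)$. By Theorem \ref{thm:pipi}, we obtain a manifold $D_1$ and an $\epsilon_1$-equivalence of pairs over $B$,
$$g\colon (D_1,\bd D_1)\to(E,N).$$
Let $f=g|\bd D_1$. At this point $f$ is controlled over $B$, but not over $B'$.

\medskip
\noindent\emph{Step 3: the new gluing map.}
Since $f$ is an $\epsilon_1$-equivalence over $B$, Theorem \ref{thm:surgery}(i) gives $r_*q_*t(f)=0$. But $r$ is a homotopy equivalence, so
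$$q_*t(f)=0\in H_{n-1}(B';\bL).$$
Now apply Theorem \ref{thm:surgery}(i) over $B'$. It gives a normal bordism $W_1$ from $f$ to an $\eta_1$-equivalence $f_1$ over $B'$. Both ends of $W_1$ are $\epsilon_1$-equivalences over $B$, so that $\sigma_{rq}(W_1)\in H_n(B;\bL)$ is defined. By Theorem \ref{thm:surgery}(iii) over $B'$, there is a normal bordism $W_2$ from $f_1$ to an $\eta_2$-equivalence $h'$ over $B'$, with
$$\sigma_q(W_2)=-r_*^{-1}\sigma_{rq}(W_1).$$
Then $\sigma_{rq}(W_1\cup W_2)=0$. By Theorem \ref{thm:surgery}(ii) over $B$, we may replace $W_1\cup W_2$ by a bordism
$$W\to N\times I$$
from $f$ to $h'$ which is an $\epsilon_2$-equivalence over $B$.

\medskip
\noindent\emph{Step 4: the new patch space.}
Put $D'=D_1\cup W$ and $P'=C'\cup_{h'}D'$. Define $F\colon P'\to P$ to be the identity on $C'$ and $g$ on $D_1$, and to be the projection to $N$ on $W$ and on the mapping cylinder of $h'$. Then $F$ and $F|D'\colon D'\to E$ are $c\epsilon_2$-equivalences over $B$.

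By (b), the map $\phi F|D'\colon D'\to B'$ is $(c\epsilon_2,2)$-connected over $B$. Its restriction to $\bd D'$ is $qh'$, which is $(c\eta_2,2)$-connected over $B'$. By Theorem \ref{thm:bw}(ii), we can change $\phi F$ on $D'$, by a $c\epsilon_2$-homotopy over $B$ rel $\bd D'$, so that it becomes $(\eta,2)$-connected over $B'$. Let $u'\colon P'\to B'$ be the result.

The map $u'$ is a $c\epsilon_2$-equivalence over $B$, and hence an $\epsilon$-equivalence. Property (P1) for $u'$ comes from Step 3, property (P2) comes from (b) because $k\leq l$, and (P3) has just been arranged.
\end{proof}

Thus there is no obstruction to improving the control, once the control map is a homotopy equivalence. Hypotheses (i) and (ii) of Theorem B are needed to start the process.

\begin{proposition}\label{prop:start}
There is a finite polyhedron $B_0\simeq X$, of dimension $2n+4$, with the following property. For every $\eta>0$ there is an $\eta$-patch space $u_0\colon P_0\to B_0$ such that $u_0$ is a homotopy equivalence.
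\end{proposition}

\begin{proof}
Klein's embedding theorem \cite[Theorem~A]{klein} says that a $j$-connected map from a finite $k$-complex to an $n$-dimensional Poincar\'e complex underlies a Poincar\'e embedding, provided that $k\leq n-3$ and $j\geq 2k-n+2$. We apply it to the $k$-skeleton $K$ of $X$, with $j=k$. It gives a decomposition
$$X\simeq K\cup_VE_0$$
into two finite Poincar\'e pairs, with $V\to K$ an $l$-connected map. The spaces $V$, $K$ and $E_0$ all have fundamental group $\pi$. The cohomology of $K$ vanishes above degree $l$, and so does that of $E_0$, by the duality argument in Step 2. Both pairs are therefore reducible, by Lemma \ref{lem:reducible}. By Wall's $\pi$--$\pi$ theorem \cite[Chap.~4]{wall}, both are homotopy equivalent to manifolds with boundary. Hence
$$X\simeq P=C\cup_hD,$$
with $\bd C\to C$ a $k$-connected map. Let $B_0=B'$ be a thickening of $P$.

We now follow the proof of Proposition \ref{prop:step}, with $B$ a point. Property (P3) was used there only to apply Theorems \ref{thm:pipi} and \ref{thm:surgery} over $B$, and we use ordinary surgery in their place. Step 1 gives $C'$, $N$, $E$ and a $(c\eta_0,2)$-connected map $q\colon N\to B_0$, with $\pi_1N\cong\pi_1E\cong\pi$. In Step 2, Wall's $\pi$--$\pi$ theorem gives a homotopy equivalence $g\colon(D_1,\bd D_1)\to(E,N)$, with boundary $f$.

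We claim that $q_*t(f)=0$ in $H_{n-1}(B_0;\bL)$. In case (i), we have $X\simeq C'\cup_fD_1$. So $q_*s(f)=0$ by (S3), and the claim follows from (S1). In case (ii), the map $q$ extends over $C'$ and the map $qf$ extends over $D_1$. Hence $q_*t(f)$ has $2$-power order, by Lemma \ref{lem:odd}. Its image in $L_{n-1}(\bZ)$ is the surgery obstruction of a homotopy equivalence, so $q_*t(f)$ lies in reduced homology. But
$$\widetilde H_{n-1}(X;\bL)\otimes\Ztwo\cong\widetilde H_{n-1}(S^n;\bL)\otimes\Ztwo=L_{-1}(\bZ)\otimes\Ztwo=0,$$
and the claim follows.

By Theorem \ref{thm:surgery}(i), there is a normal bordism $W_1$ from $f$ to an $\eta_1$-equivalence $f_1$ over $B_0$. Its Wall obstruction has the form
$$\sigma(W_1)=A(\alpha),\qquad\alpha\in H_n(B_0;\bL).$$
In case (ii) this holds because $\pi=1$, so that $A$ is onto. In case (i) we have $q_*s(f)=0$, and $q_*s(f_1)=0$ by (S4). Therefore $\bd\sigma(W_1)=0$ in $\bS_n(B_0)$ by (S2), and $\alpha$ exists by exactness.

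Choose a normal bordism $W_2$ from $f_1$ to an $\eta_2$-equivalence $h'$ over $B_0$, with $\sigma_q(W_2)=-\alpha$. The Wall obstruction of $W_1\cup W_2$ vanishes, so surgery rel boundary turns this bordism into a homotopy equivalence $W\to N\times I$. Step 4 now gives the required patch space.
\end{proof}

\section{The proof of Theorem B (passing to the limit)}\label{sec:limit}

Start with the polyhedron $B_0$ of Proposition \ref{prop:start}. Suppose that polyhedra $B_0,\dots,B_i$ and maps $r_j\colon B_{j+1}\to B_j$, for $j<i$, have been chosen. We write $r_{j,i}\colon B_i\to B_j$ for the composites.

Choose $\epsilon_i>0$ so that every set of diameter at most $\epsilon_i$ in $B_i$ has an image of diameter at most $2^{-i}$ in $B_j$, for all $j\leq i$. Let $\delta_i$ be given by Proposition \ref{prop:step} for $(B_i,\epsilon_i)$, and take it so small that $\delta_i$-patch spaces over $B_i$ are $\epsilon_i$-Poincar\'e. Choose a $\delta_i$-patch space $u_i\colon P_i\to B_i$. For $i=0$ this is done by Proposition \ref{prop:start}. For $i>0$ it is done by applying Proposition \ref{prop:step} to $P_{i-1}$, with $\eta=\delta_i$. Finally, let $B_{i+1}$ be a thickening of $P_i$, with retraction $\rho_i$, and put $r_i=u_i\rho_i$.

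For $m\geq 1$, the map $r_m$ is an $\epsilon_{m-1}$-equivalence over $B_{m-1}$. So there are maps $g_m\colon B_m\to B_{m+1}$ and homotopies
$$H_m\colon r_mg_m\simeq 1,\qquad H'_m\colon g_mr_m\simeq 1,$$
whose tracks have images of diameter at most $2^{1-m}$ in every $B_j$ with $j<m$. Define
$$Z=\varprojlim\,(B_i,r_i),\qquad d(z,z')=\sup_j\ \min\{d_{B_j}(z_j,z'_j),\,2^{-j}\}.$$
This is a compact metric space of dimension at most $2n+4$. Let $\theta_i\colon Z\to B_i$ denote the projections. In the estimates below, the implied constants are absolute.

\begin{lemma}\label{lem:anr}
The space $Z$ is an ANR. For each $i\geq 1$ there is a map $G_i\colon B_i\to Z$ which is an $O(2^{-i})$-equivalence over $Z$, and $\theta_jG_i$ is within $2^{2-i}$ of $r_{j,i}$ for $j<i$.
\end{lemma}

\begin{proof}
Fix $i$ and $j$, and consider the maps $r_{j,m}\,g_{m-1}\cdots g_i\colon B_i\to B_j$ for $m\geq\max(i,j)$. The homotopy $H_m$ joins consecutive terms, and moves points by at most $2^{1-m}$ when $m>j$. So the sequence converges uniformly. The limits, for varying $j$, define a map $G_i\colon B_i\to Z$ with $G_i=G_{i+1}g_i$. Summing the errors gives the stated estimate for $\theta_jG_i$. This estimate has the following consequence.
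\begin{enumerate}
\item[$(*)$] If a subset of $B_i$ has images of diameter $O(2^{-i})$ in all $B_j$ with $j<i$, then its image under $G_i$ has diameter $O(2^{-i})$.
\end{enumerate}

For $j=i$, concatenating the same homotopies gives a homotopy $\theta_iG_i\simeq 1$ in $B_i$. By $(*)$, its tracks have images of diameter $O(2^{-i})$ in $Z$.

In the other direction, $G_{m+1}H'_m\theta_{m+1}$ is a homotopy from $G_m\theta_m$ to $G_{m+1}\theta_{m+1}$, with tracks of diameter $O(2^{-m})$. The maps $G_m\theta_m$ converge uniformly to the identity of $Z$. Concatenating over $m\geq i$, we get a homotopy $G_i\theta_i\simeq 1$ with tracks of diameter $O(2^{-i})$.

Thus $G_i$ is an $O(2^{-i})$-equivalence. In particular, $Z$ is $\lambda$-dominated by a finite polyhedron for every $\lambda>0$. By Hanner's criterion \cite{hanner}, it is an ANR.
\end{proof}

\begin{proof}[The proof of Theorem B]
By Lemma \ref{lem:anr}, the space $Z$ is a compact, finite-dimensional ANR homotopy equivalent to $X$. It remains to compute its local homology.

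Consider $v_i=G_{i+1}|P_i\colon P_i\to Z$. The deformation of $B_{i+1}$ into $P_i$ is stationary over $B_i$. Hence, by $(*)$, the map $v_i$ is an $O(2^{-i})$-equivalence over $Z$. The space $P_i$ is $\epsilon_i$-Poincar\'e over $B_i$. By $(*)$ again, and the choice of $\epsilon_i$, it is $O(2^{-i})$-Poincar\'e over $Z$. Since $i$ is arbitrary, $Z$ is $\lambda$-Poincar\'e over itself for every $\lambda>0$.

Let $U$ and $V$ be open subsets of $Z$ with $\overline V\subset U$. Take $\lambda$ small compared with the distance from $\overline V$ to $Z\setminus U$. The $\lambda$-controlled inverse of the duality map, together with its chain homotopies, shows that the kernel and cokernel of
$$-\cap[Z]\colon H^j(U;\bZ)\longrightarrow H^{\mathrm{lf}}_{n-j}(U;\bZ)$$
map to zero in the corresponding kernel and cokernel for $V$. Cap product therefore gives an isomorphism in the direct limit over the neighbourhoods of a point $z$. The limit on the right is $H_{n-j}(Z,Z\setminus\{z\};\bZ)$. Since $Z$ is locally contractible, the limit on the left is $\bZ$ for $j=0$, and zero otherwise. So $Z$ is a homology $n$-manifold.
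\end{proof}

\section{The proof of Theorem A}\label{sec:example}

Fix an odd prime $p$. We write $\cP^1$ for the first Steenrod power, of degree $2p-2$, and apply it to an integral class after reducing mod $p$. The following lemma is a form of Thom's obstruction to representing homology classes by manifolds.

\begin{lemma}\label{lem:thom}
Let $N$ be a closed $n$-manifold, and let $y\in H^{n-2p+2}(N;\bZ)$ be a torsion class. Then $\la\cP^1y,[N]\ra=0$.
\end{lemma}

\begin{proof}
Let $U$ be the Thom class of the stable normal bundle of $N$, and write $\cP^1U=w\cup U$. Wu's formula gives
$$\la\cP^1y,[N]\ra=\pm\la w\cup y,[N]\ra .$$
Oriented topological bundles have Sullivan's $KO[1/2]$-orientation \cite[Chap.~5]{mm}. The first $k$-invariant of the summand of $ko_{(p)}$ containing the unit is $\beta\cP^1$, where $\beta$ is the $\Zp$-Bockstein. Hence $\beta\cP^1U=0$, and $w$ lifts to $H^{2p-2}(N;\Zp)$. The product of this lift with $y$ is a torsion element of the torsion-free group $H^n(N;\Zp)$, so it is zero.
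\end{proof}

Let $Y_a=S^2\cup_{p^a}e^3$. Let $x\in H^3(Y_a;\bZ)\cong\bZ/p^a$ be the pullback of the generator under the pinch map $Y_a\to S^3$. Recall that $\pi_{2p}(S^3)$ contains an element $\alpha_1$ of order $p$, which is detected by $\cP^1$ in its mapping cone.

\begin{lemma}\label{lem:lift}
For some $a\geq 1$, the element $\alpha_1$ lifts to an element $\gamma\in\pi_{2p}(Y_a)$.
\end{lemma}

\begin{proof}
There are maps $Y_a\to Y_{a+1}$, of degree $p$ on $S^2$, which are compatible with the pinch maps. Let $Y_\infty$ be the telescope. The map $Y_\infty\to S^3$ is an isomorphism on homology mod $p$. Its homotopy fibre $\Phi$ is simply-connected and acyclic mod $p$, so the homotopy groups of $\Phi$ are uniquely $p$-divisible. The boundary of $\alpha_1$ in $\pi_{2p-1}(\Phi)$ is killed by $p$, and must vanish. Thus $\alpha_1$ lifts to $Y_\infty$, and by compactness to some $Y_a$.
\end{proof}

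\begin{proposition}\label{prop:complex}
Let $n=2p+1$. There is a finite, simply-connected Poincar\'e complex $X$ of dimension $n$ such that
\begin{enumerate}
\item[(i)] $H_*(X;\Ztwo)\cong H_*(S^n;\Ztwo)$;
\item[(ii)] $\nu_X$ is trivial over the $\lfloor n/2\rfloor$-skeleton;
\item[(iii)] there is a torsion class $x\in H^3(X;\bZ)$ with $\la\cP^1x,[X]\ra\neq 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $Y=Y_a$ and $\gamma$ as in Lemma \ref{lem:lift}. Let $M$ be the boundary of a regular neighbourhood of $Y$ in $\bR^{n+1}$. It is a closed, simply-connected $n$-manifold. Its reduced integral homology is $\bZ/p^a$ in degrees $2$ and $n-3$, is $\bZ$ in degree $n$, and vanishes otherwise. The projection $M\to Y$ is $(n-3)$-connected, and $n-3\geq 4$. So it has a homotopy section, whose image we may take to lie in the complement $M_0$ of an open disc. We regard $x$ as a class on $M$ and on $M_0$, and $\gamma$ as an element of $\pi_{n-1}(M_0)$.

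Write $M=M_0\cup_\psi e^n$, and define
$$X=M_0\cup_{\psi+\gamma}e^n .$$
Since $H_{n-1}(M_0)=0$, this complex has the same homology as $M$. There is a map
$$X\longrightarrow M_0\cup_\psi e^n\cup_\gamma e^n$$
which is the identity on $M_0$, and sends $[X]$ to the sum of the two top cells. Consequently, the value on $[X]$ of a cup product of two classes of positive degree, or of $\cP^1x$, is the sum of the corresponding values on $M$ and on $Y\cup_\gamma e^n$.

In $Y\cup_\gamma e^n$, such a cup product into degree $n$ is zero, because $2\dim Y=6<n$. Thus $X$ has the same cup product pairings as $M$, with coefficients in every finite prime field. It follows that $X$ is a Poincar\'e complex. The value of $\cP^1x$ on $M$ is zero, by Lemma \ref{lem:thom}. Its value on $Y\cup_\gamma e^n$ is non-zero, because $\gamma$ lifts $\alpha_1$. This proves (iii), and (i) is clear from the homology.

Up to homotopy, $X$ has cells only in dimensions $0$, $2$, $3$, $n-3$, $n-2$ and $n$. Since $3\leq\lfloor n/2\rfloor=p<n-3$, its $\lfloor n/2\rfloor$-skeleton is a Moore space of type $(\bZ/p^a,2)$. The groups $\pi_2(BG)$ and $\pi_3(BG)$ have order $2$, so every stable spherical fibration over this space is trivial. This proves (ii).
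\end{proof}

\begin{proof}[The proof of Theorem A]
Let $X$ be the complex of Proposition \ref{prop:complex}. It satisfies the hypotheses of Theorem B, case (ii). Hence it is homotopy equivalent to a closed, simply-connected homology manifold $Z_0$ of dimension $2p+1$.

For $n=2p+1$, put $Z=Z_0$ and $y=x$. For $n=2p+1+j$ with $j\geq 1$, put $Z=Z_0\times S^j$ and $y=x\times\iota$, where $\iota$ generates $H^j(S^j;\bZ)$. In both cases $Z$ is a closed, oriented homology $n$-manifold, and it is simply-connected unless $j=1$. The class $y\in H^{n-2p+2}(Z;\bZ)$ is torsion, and $\la\cP^1y,[Z]\ra\neq 0$.

Let $f\colon N\to Z$ be a map from a closed, oriented $n$-manifold. By Lemma \ref{lem:thom},
$$\deg(f)\cdot\la\cP^1y,[Z]\ra=\la\cP^1f^*y,[N]\ra=0\in\bF_p .$$
So $p$ divides $\deg(f)$. A $TOP$ reduction of $\nu_Z$ would give a map of degree one from a closed manifold, by transversality. Therefore no such reduction exists.
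\end{proof}

\end{document}
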